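\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}
\usepackage{fullpage}

\def\M{{\mathcal{M}}}
\def\oM{\overline{\mathcal{M}}}
\def\cA{{\mathcal{A}}}
\def\cP{{\mathcal{P}}}
\def\cQ{{\mathcal{Q}}}
\def\cN{{\mathcal{N}}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\eps{\varepsilon}
\def\Vol{{\rm Vol}}
\def\Res{\operatorname{Res}}
\def\fp{{\rm f.p.}\!}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}

\title{Exact volumes for Liouville gravity on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
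The correlation numbers of Liouville gravity are integrals over moduli spaces of curves. They are expected to quantize the Masur--Veech and Weil--Petersson volumes, and to be computed by matrix models. Starting from the probabilistic definition of Liouville theory, we evaluate them on the sphere, for every number of points and every $\gamma\in(0,2)$, when the matter is a free boson with background charge and the momenta are positive. The answer is a product of Gamma factors and an explicit piecewise polynomial. We deduce the conjecture of Belavin and Zamolodchikov for the whole odd sector of the $(2,p)$ minimal strings, and the convergence of these integrals to Mirzakhani's volumes. The proof rests on an induction formula, obtained by integrating the BPZ equation against a quadratic differential.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

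\subsection{Liouville gravity on the sphere} Let $\gamma\in(0,2)$ and $n\geq 3$. Throughout the text,
\[
\eps=\frac{\gamma^2}{4},\qquad \kappa=1-\eps,\qquad Q=\frac2\gamma+\frac\gamma2,\qquad \Delta(\alpha)=\frac{\alpha(2Q-\alpha)}{4},\qquad l(x)=\frac{\Gamma(x)}{\Gamma(1-x)}.
\]
Let $h$ be the Gaussian free field on $\CC$ with covariance $\log(|y|_+|y'|_+/|y-y'|)$, where $|y|_+=\max(|y|,1)$. Its multiplicative chaos is the random measure $M=\lim_{r\to0}r^{\gamma^2/2}e^{\gamma h_r(y)}d^2y$, where $h_r$ is the circle average. Given weights $\alpha_i<Q$ with $s\coloneqq(\sum\alpha_i-2Q)/\gamma>0$, the {\em Liouville correlation function} of David--Kupiainen--Rhodes--Vargas~\cite{DKRV} is
\begin{equation}\label{eq:C}
C_\alpha(z)=\Gamma(s)\prod_{i<j}|z_i-z_j|^{-\alpha_i\alpha_j}\;\EE\bigg[\Big(\int_\CC |y|_+^{\gamma^2s}\prod_i|y-z_i|^{-\gamma\alpha_i}\,M(dy)\Big)^{-s}\bigg].
\end{equation}
Factors involving a point at infinity are omitted. This is $\gamma/2$ times the function of~\cite{KRV2} with cosmological constant $1$. It is M\"obius covariant, with conformal weight $\Delta(\alpha_i)$ at $z_i$.

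For $a\in\RR^n$ and a non-empty subset $S$ of $\{1,\ldots,n\}$, we write $a|_S=(a_i)_{i\in S}$ and
\[
a_S\coloneqq\kappa+\sum_{i\in S}(a_i-\kappa).
\]
Let $\cA_n$ be the set of vectors $a$ such that:
\begin{itemize}
\item $\sum a_i=(n-2)\kappa$, and $a_S\neq0$ for all proper subsets $S$;
\item all coordinates are positive, except possibly one, which then lies in $(-\eps,0)$.
\end{itemize}
Put $\alpha(x)=Q-2|x|/\gamma$ and $\beta(x)=2(\kappa-x)/\gamma$. For $a\in\cA_n$, the function
\[
F_a(z)\coloneqq C_{\alpha(a_1),\ldots,\alpha(a_n)}(z)\prod_{i<j}|z_i-z_j|^{\beta(a_i)\beta(a_j)}
\]
has conformal weight $1$ at each point, so it defines a measure on $\M_{0,n}$. This is Polyakov's measure for gravity coupled to a free boson of central charge $25-6Q^2<1$. Its total mass is the sphere amplitude
\begin{equation}
\Vol_n(a)\coloneqq\int_{\CC^{n-3}}F_a(0,1,\infty,z_4,\ldots,z_n)\,d^2z_4\cdots d^2z_n.
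\end{equation}
We start with what is known about these integrals.

\subsubsection*{The classical limit} Suppose that $a$ is positive. As $\gamma$ goes to $0$, the inner integral in~\eqref{eq:C} becomes the area of the flat sphere with cone angles $2\pi a_i$, and $F_a$ becomes a multiple of the volume form of Thurston and Veech~\cite{Thu,Vee}. These volumes were computed by McMullen for angles below $2\pi$~\cite{McM}, and by Sauvaget in general~\cite{Sau1}. In~\cite{Sau2}, Sauvaget recovered Weil--Petersson volumes by adding a growing number of almost flat cone points (see~\cite{WP} for subsequent work on large angles). One of his motivations was the prediction that minimal strings converge to Jackiw--Teitelboim gravity~\cite{SSS,MT}.

\subsubsection*{Positive values of $\gamma$} The case $n=3$ is the DOZZ formula, proved by Kupiainen--Rhodes--Vargas~\cite{KRV2}. For $n\geq4$, the results we know of come from physics. Di Francesco and Kutasov predicted that such amplitudes are Gamma factors times piecewise polynomials, by extrapolation from negative integer values of $s$~\cite{DFK}. Difference equations in the momenta were derived from the ground ring in~\cite{BK,KP}. Four-point numbers of minimal strings were computed from the higher equations of motion by Belavin and Al.~Zamolodchikov~\cite{BZ1}, and five-point numbers were studied in the same way by Artemev and Belavin~\cite{AB}. See also~\cite{Art2} for recent worldsheet recursions in the complex Liouville string.

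\smallskip

\noindent{\em Can one compute the volumes from the path integral, for all $n$, and do they agree with the matrix model?} For $\gamma>0$ the area is random, and the Chern--Weil theory behind the classical computations no longer applies. We show that the BPZ equation can replace it.

\subsection{The volume formula} The polynomial part of the answer is a sum over rooted trees, which we define recursively.

\begin{definition}\label{def:W}
For $a\in\RR^n$ with $\sum a_i=(n-2)\kappa$, we set
\[
W(a)\coloneqq\sum_{P}\;\prod_{j=1}^{|P|-2}(a_1+j\eps)\prod_{S\in P,\ |S|\geq2}\min(a_S,0)\,W(-a_S,a|_S),
\]
where $P$ runs over the partitions of $\{2,\ldots,n\}$ with at least two parts.
\end{definition}

The function $W$ is continuous and piecewise polynomial of degree $n-3$. It equals $1$ for $n=3$, and $\frac{1+\eps}2-\frac12\sum_{j=2}^4|a_1+a_j-\kappa|$ for $n=4$. We also set
\[
\Lambda\coloneqq\eps\, l(\eps),\qquad \lambda(x)\coloneqq\begin{cases} l(x)&\text{if }x>0,\\ \eps^{-1}(\pi l(\eps))^{x/\eps}\,l(-x/\eps)&\text{if }x<0.\end{cases}
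\]

\begin{theorem}\label{th:main}
For all $\gamma\in(0,2)$, $n\geq3$ and $a\in\cA_n$, the volume $\Vol_n(a)$ is finite and continuous in $a$, and
\[
\Vol_n(a)\prod_{i=1}^n\lambda(a_i)=\frac{W(a)}{\pi\Lambda^{n-2}}.
\]
\end{theorem}

In particular, $W$ vanishes when a coordinate is a positive integer, and the volume at such a point is obtained as a limit. This is the quantum form of the vanishing at integral angles in~\cite{Sau1,Sau2}.

\subsection{Minimal strings} Let $p=2r+1\geq5$ and $\eps=2/p$. The primary fields $\Phi_{1,k+1}$ of the $(2,p)$ minimal model are labelled by $0\leq k<r$. A vector of labels $k=(k_1,\ldots,k_n)$ belongs to the {\em odd sector} if $|k|=\sum k_i$ is odd. In this sector the fusion rules require $|k|=p-2+2N$ with $N\geq0$, and the correlation function of the minimal model is the Dotsenko--Fateev integral~\cite{DF}
\[
D_k(z)=\frac1{N!}\prod_{i<j}|z_i-z_j|^{\eps k_ik_j}\int_{\CC^N}\prod_{i,u}|w_u-z_i|^{-2\eps k_i}\prod_{u<v}|w_u-w_v|^{4\eps}\,d^2w_1\cdots d^2w_N.
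\]
The {\em correlation numbers} of the minimal string are
\[
\cN(k)\coloneqq\int_{\M_{0,n}}C_\alpha(z)D_k(z),\qquad \alpha_i=(k_i+2)\gamma/2.
\]

On the matrix model side, let $L_j$ be the Legendre polynomials, with the conventions $L_j=0$ for $j<0$ and $L_r^{(-1)}=(L_{r+1}-L_{r-1})/p$. We set
\[
\cP(u)\coloneqq\sum_{B\subset\{1,\ldots,n\}}\Big(\prod_{i\in B}\sigma_i\Big)L^{(|B|-1)}_{r-\sum_{i\in B}(k_i+1)}(u),\qquad
Z(k)\coloneqq\frac{\partial^n}{\partial\sigma_1\cdots\partial\sigma_n}\bigg|_{\sigma=0}\frac12\int_0^{u_+}\cP(u)^2du,
\]
where $u_+$ is the solution of the string equation $\cP(u)=0$ close to $1$. Following Moore--Seiberg--Staudacher~\cite{MSS}, Belavin and A.~Zamolodchikov conjectured that $\cN(k)$ equals $Z(k)$ for all $n$, up to an overall constant and a normalization of each field~\cite{BZ2}. They checked this against the physical results for $n\leq4$. Our conventions are those of~\cite{Tar}.

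\begin{theorem}\label{th:BZ}
The Belavin--Zamolodchikov conjecture holds in the odd sector. For all odd $p\geq5$, all $n\geq3$, and all $k$ with $|k|\geq p-2$ odd, we have
\[
\cN(k)=-\frac{p^3\Lambda^p}{\pi}\prod_{i=1}^n\frac{l\big((k_i+1)\eps\big)}{p\,\Lambda^{k_i+1}}\cdot Z(k).
\]
\end{theorem}

\subsection{Weil--Petersson volumes} Let $\theta\in[0,1/2)^n$ satisfy $\sum\theta_i<n-2$. In the normalization of~\cite{Sau2}, the volume of the moduli space of hyperbolic spheres with cone angles $2\pi\theta_i$ is Mirzakhani's polynomial~\cite{Mir,DN}
\[
V^{WP}_{0,n}(\theta)=\int_{\oM_{0,n}}\exp\Big(\frac{\kappa_1}2-\sum_i\frac{\theta_i^2}2\psi_i\Big),
\]
where $\kappa_1$ and $\psi_i$ are the usual tautological classes. The behaviour of $Z(k)$ for large $p$ is known~\cite{MT,Art1}. Theorem~\ref{th:BZ} turns it into a statement about the path integral.

\begin{corollary}\label{cor:JT}
If $p$ goes to infinity with $|k|$ odd and $k_i/r\to1-\theta_i$, then
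\[
\Big(\frac4p\Big)^{n-3}\frac{\pi}{\Lambda^p}\prod_{i=1}^n\frac{\Lambda^{k_i+1}}{l\big((k_i+1)\eps\big)}\cdot\cN(k)\longrightarrow V^{WP}_{0,n}(\theta).
\]
\end{corollary}

Here the $N$ integration variables of $D_k$ play the part of the simple zeros in Sauvaget's construction. We do not treat positive genus, the even sector, or general negative momenta.

\section{Induction formulas for the volumes}\label{sec:ind}

This section states an induction formula for $\Vol_n$ and solves it. The formula itself is proved in Section~\ref{sec:proof}, using the estimates of Section~\ref{sec:est}.

\subsection{Statement of the induction} We normalize the volumes by
\[
V(a)\coloneqq\pi\Lambda^{n-2}\prod_i\lambda(a_i)\cdot\Vol_n(a).
\]
For $S\subset\{1,\ldots,n\}$, we put $\varphi_S=1$ if $S\cap\{1,2,3\}$ is $\{1\}$ or $\{2,3\}$, and $\varphi_S=0$ otherwise.

\begin{theorem}\label{th:ind}
The function $V$ is finite and continuous on $\cA_n$, and $V=1$ for $n=3$. Let $n\geq4$, and let $a\in\cA_n$ have $a_1$ as its smallest coordinate. Put $b=(a_1+\eps,a_2,\ldots,a_n)$, and assume that $2b_i\notin\ZZ$ for all $i$ and $b_S\neq0$ for all proper subsets $S$. Writing $V_S=V(-b_S,b|_S)$, we have
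\begin{equation}\label{eq:ind}
\frac{V(a)}{b_1}=\sum_{\{S_1,S_2,S_3\}}\Big(\sum_{j=1}^3\frac{\varphi_{S_j}}{b_{S_j}}\Big)\prod_{|S_j|\geq2}b_{S_j}V_{S_j}\;+\;\sum_{\{S,T\}}\varphi_S\,V_SV_T.
\end{equation}
The first sum is over the partitions of $\{1,\ldots,n\}$ in three parts such that $b_{S_j}<0$ whenever $|S_j|\geq2$. The second is over the partitions in two parts of size at least $2$ such that $b_S>0$ and $b_T>0$.
\end{theorem}

All coordinates of $b$ are positive, and $b_1<1$. Moreover
\begin{equation}\label{eq:sums}
b_{S_1}+b_{S_2}+b_{S_3}=1,\qquad b_S+b_T=\eps
\end{equation}
for all partitions in three and two parts. So the vectors on the right of~\eqref{eq:ind} lie in $\cA_m$ with $m<n$. The second sum is the reason for allowing a negative coordinate.

\subsection{Solution of the induction} Let $b\in\RR^n$ satisfy $b_S\neq0$ for all proper subsets $S$. We set $f_S=g_S=1$ if $|S|=1$, and otherwise
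\[
W_S=W(-b_S,b|_S),\qquad f_S=\min(b_S,0)W_S,\qquad g_S=-\max(b_S,0)W_S.
\]
Take commuting variables $t_i$ with $t_i^2=0$, and write $t^S=\prod_{i\in S}t_i$ and $\partial_i=t_i\,\partial/\partial t_i$. We consider the sums over non-empty proper subsets
\[
\Phi(x)=\sum_S\frac{f_S}{b_S}t^Sx^{b_S},\qquad \Psi(\bar x)=\sum_S\frac{g_S}{b_S}t^S\bar x^{b_S},
\]
where the formal variables $x$ and $\bar x$ are related by
\begin{equation}\label{eq:curve}
y\coloneqq x^{-\eps}-\eps\Phi'(x)=\bar x^{-\eps}.
\end{equation}
Such pairs of expansions are familiar from matrix quantum mechanics~\cite{AKK}. We write $\Phi_i=\partial_i\Phi$ and $\Phi_{ij}=\partial_i\partial_j\Phi$, and similarly for $\Psi$.

\begin{lemma}\label{lem:inv}
Modulo $t_1\cdots t_n$, we have $x=\bar x-\sum_Sg_St^S\bar x^{b_S+\eps}$ and $\Phi_i(x)=\Psi_i(\bar x)$.
\end{lemma}

\begin{proof}
Equation~\eqref{eq:curve} reads $x=\bar x\,(1-\eps\sum f_St^Sx^{b_S-\kappa})^{1/\eps}$. By Lagrange inversion, the coefficient of $t^S$ in $x$ is $\bar x^{b_S+\eps}$ times
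\[
\sum_{P}(-1)^{|P|}\prod_{j=0}^{|P|-2}(b_S-j\eps)\prod_{B\in P}f_B,
\]
where $P$ runs over the partitions of $S$. For $|S|\geq2$, Definition~\ref{def:W} shows that this is $-f_S+b_SW_S=-g_S$. Next, the identity $(\partial_iy)|_x\,dx=-(\partial_ix)|_y\,dy$ gives $d\Phi_i=d\Psi_i$. There is no constant of integration, because the coefficient of $t^S$ is homogeneous of degree $b_S\neq0$.
\end{proof}

\begin{proposition}\label{pr:W}
The function $W$ is symmetric, and it satisfies~\eqref{eq:ind}.
\end{proposition}

\begin{proof}
Let $\Res$ denote the coefficient of $t_1\cdots t_n\,dx/x$. It vanishes on exact forms, and it may also be computed in the variable $\bar x$.

Suppose first that $\sum b_i=(n-2)\kappa$, so that $b_S+b_T=0$ for complementary sets. The equality $\Res\Phi_1d\Phi_2=\Res\Psi_1d\Psi_2$ says that
\[
\sum_{S\ni1,\ T\ni2}\frac{f_Sf_T-g_Sg_T}{b_S}=0.
\]
Since $b_S$ and $b_T$ have opposite signs, only $S=\{1\}$ and $T=\{2\}$ contribute. These terms are $-W(b_1,b_2,\ldots)$ and $W(b_2,b_1,\ldots)$, so $W$ is symmetric.

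Now let $b$ be as in Theorem~\ref{th:ind}. The first sum of~\eqref{eq:ind}, with $W$ in place of $V$, is
\begin{align*}
\Sigma&=\tfrac12\Res\big(\Phi_1\,\partial_2\partial_3(\Phi'^2)+\Phi_{23}\,\partial_1(\Phi'^2)\big)dx
=\Res\big(\Phi_1\Phi_2'\Phi_3'\,dx-\Phi_1\Phi_{23}\,d\Phi'\big)\\
&=\Res\Phi_1\Phi_{23}\,x^{-\eps-1}dx+\eps^{-1}\Res\Phi_1\big(\Phi_{23}\,dy+\eps\Phi_2'\Phi_3'\,dx\big).
\end{align*}
Applying $\partial_3$ at fixed $y$ to $\Phi_2=\Psi_2$ shows that the last bracket is $\Psi_{23}\,dy$. As $dy=-\eps\bar x^{-\eps-1}d\bar x$, we get
\[
\Sigma=\sum_{S\ni1,\ T\ni2,3}\frac{f_Sf_T-g_Sg_T}{b_Sb_T}.
\]
The term $S=\{1\}$ is $W(a)/b_1$. In the other terms $f_Sf_T=0$ by~\eqref{eq:sums}, so they add up to the opposite of the second sum of~\eqref{eq:ind}.
\end{proof}

Up to the order of the coordinates, the assumptions of Theorem~\ref{th:ind} hold on a dense subset of $\cA_n$. Both $V$ and $W$ are symmetric and continuous, so $V=W$ by induction on $n$. Thus Theorem~\ref{th:ind} implies Theorem~\ref{th:main}.

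\section{Degenerations of correlation functions}\label{sec:est}

\subsection{Results from Liouville theory} We use the following facts.

\smallskip

\noindent{\em Scaling} (see~\cite{RV,DKRV}). The law of $h$ modulo constants is invariant under similarities. Let $B$ be a disc of radius $r$, and let $h(\partial B)$ be the mean of $h$ on its boundary. Then $M(B)=r^{\gamma Q}e^{\gamma h(\partial B)}Y_B$, where $Y_B$ has a fixed law, with finite moments of all orders in $(-\infty,1/\eps)$. For $D_r=\{|y|<r\}$ and $r<1$, the variable $h(\partial D_r)$ has variance $\log(1/r)$ and is independent of $Y_{D_r}$. Hence, for $0<c<1/\eps$,
\begin{equation}\label{eq:xi}
\EE\Big[\Big(\int_{r<|y|<2r}|y|^{2b-2}M(dy)\Big)^c\Big]\lesssim r^{\xi(c)},\qquad\xi(c)=2(b+\eps)c-2\eps c^2.
\end{equation}
Note that $\xi(1)=\xi(b/\eps)=2b$. The measure $|y|^{-\gamma\alpha}M$ is locally finite for $\alpha<Q$.

\smallskip

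\noindent{\em The BPZ equation}~\cite{KRV1}. A correlation function $C(x,z)$ with weight $-\gamma/2$ at $x$ satisfies
\begin{equation}\label{eq:BPZ}
\frac1\eps\partial_x^2C+\sum_i\Big(\frac{\Delta(\alpha_i)}{(x-z_i)^2}+\frac{1}{x-z_i}\partial_{z_i}\Big)C=0.
\end{equation}

\noindent{\em The DOZZ formula and the reflection coefficient}~\cite{KRV2}. We have
\begin{equation}\label{eq:DOZZ}
C_\alpha(0,1,\infty)=\frac\gamma2\Big(\pi l(\eps)(\gamma/2)^{2\kappa}\Big)^{-s}\frac{\Upsilon'(0)}{\Upsilon(\gamma s/2)}\prod_{i=1}^3\frac{\Upsilon(\alpha_i)}{\Upsilon(\alpha_i-\gamma s/2)},
\end{equation}
where $\Upsilon$ is entire and $\Upsilon(z+\gamma/2)=l(\gamma z/2)(\gamma/2)^{1-\gamma z}\Upsilon(z)$. Replacing a weight $Q+2b/\gamma$ by $Q-2b/\gamma$ multiplies the right-hand side by
\[
R(b)=-(\pi l(\eps))^{b/\eps}\,\frac{\Gamma(-b)\Gamma(-b/\eps)}{\Gamma(b)\Gamma(b/\eps)}.
\]
Finally, for $0<b<\eps$ and $v\to\infty$,
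\begin{equation}\label{eq:tail}
\mathbb P\Big(\int_{D_1}|y|^{-\gamma\alpha(b)}M(dy)>v\Big)\sim\frac{-R(b)}{\Gamma(1-b/\eps)}\,v^{-b/\eps}.
\end{equation}

We will often rewrite~\eqref{eq:C} as follows. Let $\nu$ be a non-negative combination of uniform measures on circles, of total mass $s$, and let $U(y)=\int\log|y-y'|\,d\nu(y')$. The Cameron--Martin formula for the variable $-\gamma h(\nu)$ gives
\begin{equation}\label{eq:CM}
\begin{gathered}
C_\alpha(z)=\Gamma(s)\prod_{i<j}|z_i-z_j|^{-\alpha_i\alpha_j}\,e^{\frac{\gamma^2}2\int Ud\nu}\;\EE\big[e^{\gamma h(\nu)}A_\nu^{-s}\big],\\
A_\nu=\int e^{\gamma^2U(y)}\prod_i|y-z_i|^{-\gamma\alpha_i}M(dy).
\end{gathered}
\end{equation}
The variable under the expectation does not change if a constant is added to $h$.

\subsection{Upper bounds} Consider a small chart of $\oM_{0,m}$, centered at a curve with dual tree $\mathcal T$. Let $t_e$ be the smoothing parameter of the edge $e$, and let $\ell_e=-\log|t_e|$. We hang $\mathcal T$ from a vertex, and we place $\infty$ at a non-special point of the corresponding component. Let $r_v$ be the product of the $|t_e|$ over the edges above the vertex $v$. Then $|z_i-z_j|\asymp r_v$, where $v$ is the highest vertex on the path from $i$ to $j$. For each $v$ we choose a disc $B_v$ of radius $\asymp r_v$, whose distances to the marked points and to the other discs are those of an extra leg at $v$.

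For a covariant function $F$ with conformal weights $\Delta_i$, we put
\[
\|F\|=|F|\prod_e\prod_{i\text{ below }e}|t_e|^{2\Delta_i}.
\]
The {\em logarithmic measure} of the chart is $\prod_e d^2t_e/|t_e|^2$ times the Lebesgue measure in the other coordinates. If all $\Delta_i$ equal $1$, then the measure defined by $F$ has density $\asymp\|F\|\prod_e|t_e|^{-2}$ with respect to it.

\begin{lemma}\label{lem:bound}
Choose masses $s_v\geq0$ with $\sum_vs_v=s$. Let $\alpha_e=\sum\alpha_i-\gamma\sum s_v$, where both sums are over one side of $e$. (The value $\Delta(\alpha_e)$ does not depend on the side.) Then
\[
\|C_\alpha\|\lesssim\prod_e|t_e|^{2\Delta(\alpha_e)}.
\]
If both sides of an edge $e_0$ have positive mass, then the bound may be multiplied by $\ell_{e_0}^{-1/2}$. The constants are locally uniform in $\alpha$ and $(s_v)$.
\end{lemma}

\begin{proof}
In~\eqref{eq:CM}, we let $\nu$ give mass $s_v$ to $\partial B_v$. Let $A_v$ be the contribution of $B_v$ to $A_\nu$, and let $A^\flat=\sum A_v$. If $y_v$ is the center of $B_v$, then
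\[
A_v\asymp w_v\,e^{\gamma h(\partial B_v)}Y_{B_v},\qquad w_v=r_v^{\gamma Q}e^{\gamma^2U(y_v)}\prod_i|y_v-z_i|^{-\gamma\alpha_i}.
\]
We have $(A^\flat)^{-s}\leq\prod A_v^{-s_v}$, and the $Y_{B_v}$ have all negative moments. So, for every variable $H\geq0$ and every $\eta>0$, H\"older's inequality gives
\begin{equation}\label{eq:H}
\EE\big[e^{\gamma h(\nu)}(A^\flat)^{-s}H\big]\lesssim\|H\|_{L^{1+\eta}}\prod_vw_v^{-s_v}.
\end{equation}
We take $H=1$ and collect the powers of $|t_e|$ in~\eqref{eq:CM}. If $s'$ is the mass below $e$, and $i,j$ run over the legs below $e$, then the exponent is
\[
-\sum_{i<j}\alpha_i\alpha_j+\gamma s'\sum_i\alpha_i-\gamma Qs'-\frac{\gamma^2s'^2}2=2\Delta(\alpha_e)-2\sum_i\Delta(\alpha_i).
\]

For the second claim, take a round annulus of logarithmic width $\ell_{e_0}-O(1)$ that separates the discs below $e_0$ from the others. Write $A^\flat=A'+A''$ and $s=s'+s''$ accordingly. Let $X$ be the difference between the means of $h$ on the inner and outer boundary circles. Modulo constants, $h=X\phi+h_0$, where $h_0$ is independent of $X$, and $\phi$ is deterministic, equal to $1$ inside the annulus' inner circle and to $0$ outside its outer circle. The density of $X$ is $O(\ell_{e_0}^{-1/2})$, and
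\begin{equation}\label{eq:beta}
\Gamma(s)\int_\RR e^{\gamma s'x}(e^{\gamma x}A'+A'')^{-s}dx=\gamma^{-1}\Gamma(s')\Gamma(s'')\,A'^{-s'}A''^{-s''}.
\end{equation}
Integrating over $X$ first, we gain a factor $\ell_{e_0}^{-1/2}$ in~\eqref{eq:H}. This applies whenever $H$ depends only on $h$ modulo constants on one side of the annulus.
\end{proof}

\subsection{Factorization}

\begin{lemma}\label{lem:fact}
{\rm(a)} Suppose that a group of points of total weight $\alpha'<Q$ is contracted to a point by homotheties. Then the expectation in~\eqref{eq:C} tends to its value for a single point of weight $\alpha'$.

{\rm(b)} Consider three groups of points: $t_1z_i$ for $i\in S$, some points $w_k\in\CC^*$, and $z_j/t_2$ for $j\in T$, with $z_j\in\CC^*$. Let $\alpha',\alpha''<Q$ satisfy $\alpha'+\alpha''=2Q+\sum_k\alpha_k$. Let $C'$ be the correlation function of the $z_i$ with an extra weight $\alpha'$ at $\infty$, and $C''$ that of the $z_j$ with an extra weight $\alpha''$ at $0$. Assume that their exponents $s'$ and $s''$ are positive. Put $L=\ell_1+\ell_2$. If $L\to\infty$ and $((Q-\alpha')\ell_1-(Q-\alpha'')\ell_2)/\sqrt L\to m$, then
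\begin{multline*}
C\sim\frac{e^{-m^2/2}}{\gamma\sqrt{2\pi L}}\;C'C''\;|t_1|^{2\Delta(\alpha')-2\sum_S\Delta(\alpha_i)}\,|t_2|^{2\Delta(\alpha'')+2\sum_T\Delta(\alpha_j)}\\
\times\prod_k|w_k|^{-\alpha_k(2Q-\alpha')}\prod_{k<k'}|w_k-w_{k'}|^{-\alpha_k\alpha_{k'}}.
\end{multline*}
Both statements are locally uniform in the remaining positions.
\end{lemma}

\begin{proof}
(a) Place the limit point at $0$, and let $D_r$ be a disc twice as large as the group. Outside $D_r$, the integrand converges, and it is $O(|y|^{-\gamma\alpha'})$ near $0$. The contribution of $D_r$ is $r^{\gamma(Q-\alpha')}e^{\gamma h(\partial D_r)}$ times a tight variable, so it tends to $0$ in probability. The mass of a fixed disc away from the points provides the domination.

(b) We have $s=s'+s''$. In~\eqref{eq:CM}, we let $\nu$ give masses $s'$ and $s''$ to the circles $|y|=|t_1|$ and $|y|=1/|t_2|$. Rescale these two circles to the unit circle, and subtract the mean of $h$ on each. We obtain two fields $h'$ and $h''$ with the law of $h$. Their cross-covariance tends to $0$, so they are asymptotically independent.

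Cutting $A_\nu$ along $|y|=1$, we write $A_\nu=N'A'+N''A''$. Here $N'$ and $N''$ collect the exponentials of the two means and the constant factors produced by the rescalings. As in (a), the differences between $A',A''$ and the integrals that define $C',C''$ for the fields $h',h''$ tend to $0$ in probability. Indeed, the region $|y|\asymp1$ contributes $e^{-\gamma(Q-\alpha')\ell_1+O(\sqrt L)}$ to $A'$, and similarly for $A''$.

The variable $X=\gamma^{-1}\log(N'/N'')$ is Gaussian, with variance $L$ and mean $(Q-\alpha')\ell_1-(Q-\alpha'')\ell_2+O(1)$. We collect the deterministic factors as in Lemma~\ref{lem:bound}. They give the powers of $|t_1|$, $|t_2|$, $|w_k|$ and $|w_k-w_{k'}|$ in the statement, together with the products of distances in $C'$ and $C''$. What remains is
\[
\Gamma(s)\,\EE\big[e^{\gamma s'X}(e^{\gamma X}A'+A'')^{-s}\big].
\]
For fixed $x$, the density of $X$ at $x$ is equivalent to $e^{-m^2/2}/\sqrt{2\pi L}$. Conditioning on $X=x$ adds to $h$ a function which is affine in $\log|y|$ between the two circles, with slope $O(L^{-1/2})$ in probability, and locally constant elsewhere. Since $\alpha',\alpha''<Q$, this does not change the limit law of $(A',A'')$. The contributions of a disc inside the first circle and of a disc outside the second one are unaffected by the conditioning, and they provide the domination. We conclude by~\eqref{eq:beta}.
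\end{proof}

\subsection{The degenerate field near a marked point} For an integer $d\geq0$ and a function $u$ on $\{|t|<1/2\}$, let $\|u\|_d$ be the least $K$ such that $|u-P|\leq K|t|^d$ for some polynomial $P(t,\bar t)$ of degree less than $d$ with coefficients bounded by $K$.

\begin{lemma}\label{lem:taylor}
In a chart as above, let $z_i$ be a leg at the vertex $v$, of weight $\alpha(b)$ with $b>0$ and $2b\notin\ZZ$. Add a point of weight $-\gamma/2$ at $x=z_i+rt$, where $|r|$ is a small multiple of $r_v$, and write $C=|t|^{\gamma\alpha(b)/2}u(t)$. Then the bounds of Lemma~\ref{lem:bound}, for the tree in which $x$ is attached to $v$, hold with $\|u\|_{\lfloor2b\rfloor}$ in place of $C$.
\end{lemma}

\begin{proof}
Put $d=\lfloor2b\rfloor$ and $w=(y-z_i)/r$. The explicit factors of $u$ are uniformly smooth in $t$, so only the expectation in~\eqref{eq:CM} matters. Let $\mu$ be the measure whose total mass is $A_\nu$ at $t=0$, and let $\hat\mu$ be the associated probability measure. Then
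\[
A_\nu(t)=A_\nu(0)(1+\delta),\qquad\delta=\int\big(|1-t/w|^{2\eps}-1\big)d\hat\mu,
\]
and $A_\nu(t)\gtrsim A^\flat$. This settles the case $d=0$. For $d\geq1$, we set
\[
m=\int|w|^{-d}d\hat\mu,\qquad H_t=|t|^dm+\min\Big(1,\int_{|w|<2|t|}|t/w|^{2\eps}d\hat\mu\Big).
\]
By Jensen's inequality, the Taylor terms of degree $j<d$ of the integrand of $\delta$ have integrals $O((|t|^dm)^{j/d})$. If $H_t$ is small, then $\delta$ differs from their sum by $O(H_t)$. Therefore
\[
A_\nu(t)^{-s}=P(t,\bar t)+O\big((A^\flat)^{-s}H_t\big),
\]
where $P$ has degree less than $d$ and coefficients $O((A^\flat)^{-s}(1+m))$. The same estimate is trivial if $H_t$ is not small.

On $|w|<1$ we have $\hat\mu\leq\mu/\mu(1<|w|<2)$. This bounds $m$ and $H_t$ by functions of $h$ modulo constants on $|w|<2$, and the denominator has all negative moments. By~\eqref{eq:H}, it suffices to show that these bounds have $L^{1+\eta}$ norms $O(1)$ and $O(|t|^d)$.

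For $m$, we sum~\eqref{eq:xi} over dyadic annuli with $c>1$ close to $1$, using $\xi(c)/c>d$. For the second term of $H_t$, we use $\min(1,x)\leq x^c$ with $c$ slightly smaller than $\min(1,b/\eps)$. Then $\xi(c)>2\eps c$, so the sum over dyadic annuli is $O(|t|^{\xi(c)})$. Finally, $\xi(c)$ is close to $2b>d$.
\end{proof}

The next lemma computes the first non-analytic term. It is the $n$-point form of the fusion rules of~\cite{KRV1,KRV2}.

\begin{lemma}\label{lem:ope}
Let $z_1=0$ have weight $\alpha(b)$, with $0<b<1$ and $b\neq\eps,1/2$. Add a point of weight $-\gamma/2$ at $x$, and write $C=|x|^{\gamma\alpha(b)/2}u(x)$. Let $C'$ be the correlation function without $x$, and with weight $\alpha(b-\eps)$ at $0$. Locally uniformly in the other points, the mean of $u$ on $|x|=r$ is
\[
u(0)+c(b)\,C'\,r^{2b}+o(r^{2b}),\qquad c(b)=-\frac{\pi\eps\Lambda\,\lambda(b-\eps)}{b^2\,l(b)}.
\]
\end{lemma}

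\begin{proof}
By Lemma~\ref{lem:taylor}, we may freeze at $x=0$ any smooth factor of $u$. Let $A(x)=\int|1-x/y|^{2\eps}d\mu$ be the integral in~\eqref{eq:C}. Near $0$, the measure $\mu$ has density $(k_0+o(1))|y|^{2b-2}$ with respect to $M$, where $k_0=\prod_{i>1}|z_i|^{-\gamma\alpha_i}$. Let $A^\flat$ be the $\mu$-mass of a fixed disc away from the points, and define $\hat\mu$ and $\delta$ as in the previous proof.

Fix $c<2$ strictly between $1$ and $b/\eps$, so that $\xi(c)>2b$. Then fix $b'$ with $b<b'<\min(1,\xi(c)/2)$. By~\eqref{eq:xi} and H\"older's inequality,
\begin{equation}\label{eq:ann}
\EE\Big[(A^\flat)^{-s}\min\big(1,\mu(\rho<|y|<2\rho)/A^\flat\big)^{c'}\Big]\lesssim\rho^{2b'}\qquad\text{for all }c'\geq c.
\end{equation}

\noindent{\em Case 1: $b>\eps$.} Here $c>1$. We have
\[
|A(x)^{-s}-A(0)^{-s}(1-s\delta)|\lesssim(A^\flat)^{-s}\bigg(\Big(\int_{|y|>2r}\frac r{|y|}d\hat\mu\Big)^2+\Big(\int_{|y|<2r}\frac{r^{2\eps}}{|y|^{2\eps}}d\hat\mu\Big)^c\bigg).
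\]
By~\eqref{eq:ann} and Minkowski's inequality, the right-hand side has expectation $O(r^{2b'})$, since $c\eps<b'<1$. By the Cameron--Martin formula, the term linear in $\delta$ contributes
\[
-\int\big(|1-x/y|^{2\eps}-1\big)C_y\,d^2y
\]
to $u$. Here $C_y$ is the correlation function with weight $\alpha(b)-\gamma/2$ at $0$ and an extra weight $\gamma$ at $y$. It is integrable in $y$, and $C_y\sim|y|^{2b-2}C'$ near $0$ by Lemma~\ref{lem:fact}(a). The mean of the kernel on $|x|=r$ is $O(r^2/|y|^2)$ for $|y|>2r$. So we may rescale by $r$ and pass to the limit. The complex beta integral
\begin{equation}\label{eq:cbeta}
\int|y|^{2A-2}|1-y|^{2B-2}d^2y=\pi\, l(A)\,l(B)\,l(1-A-B),
\end{equation}
continued analytically, gives the coefficient $-\pi l(b-\eps)l(1+\eps)l(-b)$. This equals $c(b)$, because $l(x)l(1-x)=1$ and $l(1+x)=-x^2l(x)$.

\smallskip

\noindent{\em Case 2: $b<\eps$.} Here $c<1$, so~\eqref{eq:ann} holds with $c'=1$. Fix a small $\eta>0$, and cut $A(x)=A_{\rm out}+A_{\rm mid}+A_{\rm in}$ along the circles of radii $r^{1-\eta}$ and $r^{1+\eta}$. The square of $A_{\rm out}/A(0)-1$, and its mean on $|x|=r$, are both bounded by a multiple of
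\[
\hat\mu(|y|<r^{1-\eta})+\int_{|y|>r^{1-\eta}}\frac{r^2}{|y|^2}\,d\hat\mu .
\]
So the mean of $\EE[A_{\rm out}^{-s}]$ is $\EE[A(0)^{-s}]+o(r^{2b})$. Besides, $A_{\rm mid}\lesssim r^{-2\eps\eta}\mu(|y|<r^{1-\eta})$, so removing $A_{\rm mid}$ costs $O(r^{2b'-O(\eta)})=o(r^{2b})$.

On $D_r$, the field $h-h(\partial D_r)$ is the sum of a Dirichlet free field and of a harmonic function that vanishes at $0$. Replace the harmonic function by an independent copy. The new field has the same law, and it is independent of $h$ outside $D_r$. On $|y|<r^{1+\eta}$ the two fields differ by $O(r^{\eta/2})$, outside an event of probability smaller than any power of $r$.

Thus we may replace $A_{\rm in}$ by $(1+o(1))XY$, where $X=k_0r^{2b+2\eps}e^{\gamma h(\partial D_r)}$ and $Y$ is an independent copy of the integral in~\eqref{eq:tail}. (Restoring the annulus $r^{1+\eta}<|y|<r$ in $Y$ costs $o(r^{2b})$, as for $A_{\rm mid}$.) Put $\sigma=b/\eps$. Integrating~\eqref{eq:tail} gives
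\[
\Gamma(s)\,\EE_Y\big[(A_{\rm out}+XY)^{-s}-A_{\rm out}^{-s}\big]=\big(R(b)+o(1)\big)\,\Gamma(s+\sigma)\,X^\sigma A_{\rm out}^{-s-\sigma},
\]
where the term $o(1)$ is bounded and tends to $0$ with $X/A_{\rm out}$.

We have $\EE[X^\sigma]=k_0^\sigma r^{2b}$. Under the law weighted by $X^\sigma$, the variable $X$ is $r^{2\eps-2b+o(1)}$, and the weight at the origin becomes $\alpha(b)-\gamma/2+\gamma\sigma=\alpha(b-\eps)$. By dominated convergence, the coefficient of $r^{2b}$ is $R(b)C'$. Finally, $R(b)=\eps(\pi l(\eps))^{b/\eps}l(-b)l(1-b/\eps)=c(b)$.
\end{proof}

\section{Proof of the induction formula}\label{sec:proof}

The model for this section is Sauvaget's relation between the curvature of the area metric, a $\psi$-class and boundary divisors~\cite[Section~3]{Sau2}. In genus $0$ the class $\psi_1$ is supported on the boundary. Accordingly, we write $F_a$ as a divergence and compute the flux at infinity. The local identity~\eqref{eq:cons} below is the conservation law of a generator of the ground ring~\cite{Wit,BK}. Pairing it with a quadratic differential that has a single double pole gives a formula for $\Vol_n(a)$ itself, instead of a difference equation.

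\subsection{Convergence and the case $n=3$}\label{ssec:conv} Consider an edge $e$, one side of which carries a set $S$ of legs with $a_i>0$. In Lemma~\ref{lem:bound}, write the mass of this side as $|S|-1-\delta_e$. Then $\alpha_e=Q-2(a_S-2\eps\delta_e)/\gamma$, and the matter factor has conformal weight $(a_S^2-\kappa^2)/4\eps$ along $e$. So $e$ contributes the factor
\begin{equation}\label{eq:edge}
|t_e|^{2\delta_e(a_S-\eps\delta_e)}
\end{equation}
to the bound on the logarithmic density. The exponent is positive if $\delta_e$ is small and has the sign of $a_S$.

Let $a\in\cA_n$, with $a_2,\ldots,a_n>0$. In any chart, we use the sides that do not contain the leg $1$. If all $\delta_e$ vanish, then $s_v$ is the valence of $v$ minus $2$, reduced by $|a_1|/\eps<1$ at one vertex if $a_1<0$. These masses are positive, so they remain positive for small $\delta_e$. The density of $F_a$ is therefore $O(\prod e^{-c\ell_e})$ with $c>0$, locally uniformly in $a$. Hence $\Vol_n$ is finite and continuous.

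For $n=3$ and positive $a$ we have $s=1$. Formula~\eqref{eq:DOZZ} and the functional equation of $\Upsilon$ give $\Vol_3(a)=(\pi\Lambda)^{-1}\prod l(1-a_i)$, so $V=1$. The case of a negative coordinate follows by reflection, since $\lambda(x)=l(x)R(x)$ for $x<0$.

\subsection{The volume form as a divergence} From now on, $a$ and $b$ are as in Theorem~\ref{th:ind}. We set
\[
G(x,z)=C_{-\gamma/2,\alpha(b_1),\ldots,\alpha(b_n)}(x,z)\cdot D,\qquad D=\prod_i|x-z_i|^{\kappa-b_i}\prod_{i<j}|z_i-z_j|^{\beta(b_i)\beta(b_j)}.
\]
Here $s=n-3>0$. The function $G$ has conformal weight $1$ at each $z_i$ and $-1$ at $x$. Near $z_i$, it is $|x-z_i|^{2-2b_i}$ times a function of finite norm $\|\cdot\|_{\lfloor2b_i\rfloor}$.

A direct computation shows that $D$ satisfies~\eqref{eq:BPZ}, with $-\eps$ in place of $\eps$ and $1-\Delta(\alpha_i)$ in place of $\Delta(\alpha_i)$. Combining the two equations gives
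\[
\frac1\eps\partial_x\big(D\,\partial_xC-C\,\partial_xD\big)+\sum_i\partial_{z_i}\Big(\frac G{x-z_i}\Big)=0.
\]
We fix $(z_1,z_2,z_3)=(0,1,\infty)$ and eliminate the corresponding derivatives by covariance. The result is
\begin{equation}\label{eq:cons}
\frac1\eps\partial_x(\partial_xG-KG)+\sum_{i\geq4}\partial_{z_i}(v_iG)=0,
\end{equation}
where
\[
K=\sum_{i\neq3}\frac{\kappa-b_i}{x-z_i}+\frac\eps x+\frac\eps{x-1},\qquad v_i=\frac{z_i(z_i-1)}{x(x-1)(x-z_i)}.
\]
For a function $\psi$ on $\M_{0,n}$, we consider the quadratic differentials
\[
q_\psi=\sum_{i\geq4}v_i\,\partial_{z_i}\psi\;dx^2,\qquad\varphi=\frac{dx^2}{x^2(1-x)}.
\]
The product $Gq_\psi\bar\varphi$ has conformal weight $1$ at all $n+1$ points, so it is a complex density on $\M_{0,n+1}$.

In a local coordinate $t$ at $x=z_i$, this density is $|t|^{-2b_i}\bar t^{-1}u(t)\,d^2t$, with $\|u\|_{\lfloor2b_i\rfloor}$ finite. Its integral against a smooth cut-off at scale $r$ is a constant, plus a combination of powers $r^{j-2b_i}$ with $j\in\ZZ$, plus $o(1)$. We call the constant the {\em finite part}. As $2b_i\notin\ZZ$, it depends neither on the cut-off nor on the coordinate. It is bounded by a multiple of the norm of $u$, and it passes to the limit along pointwise convergent sequences of bounded norm.

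\begin{proposition}\label{pr:ward}
For every smooth function $\psi$ with compact support in $\M_{0,n}$, we have
\begin{equation}\label{eq:ward}
\frac{\pi^2\Lambda\,\lambda(a_1)}{b_1\,l(b_1)}\int_{\M_{0,n}}\psi\,F_a=\fp\int_{\M_{0,n+1}}G\,q_\psi\,\bar\varphi.
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi$ be a product of radial cut-offs at scale $r$, vanishing when $x$ is near one of the $z_i$. We test~\eqref{eq:cons} against $\chi\psi\bar\varphi$. Since $\bar\varphi$ is antiholomorphic, we get
\[
\int\chi\,Gq_\psi\bar\varphi=\int\psi\,G\bar\varphi\,\Big(\frac1\eps\big(\partial_x^2\chi+K\partial_x\chi\big)-\sum_{i\geq4}v_i\partial_{z_i}\chi\Big).
\]
We compare the constant terms as $r\to0$. Near $z_i$ with $i\neq1$, the function $G$ is integrated against $r^{-3}$ times a smooth function of $(t/r,r)$. By Lemma~\ref{lem:taylor}, this gives non-integral powers of $r$ and an error $O(r^{\lfloor2b_i\rfloor+1-2b_i})=o(1)$. For the same reason, near $0$ we may replace $K$ by $(1-b_1)/x$ and $\bar\varphi$ by $\bar x^{-2}$.

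Let $\bar u(\tau)$ be the mean of $|x|^{2b_1-2}G$ on $|x|^2=\tau$, and view $\chi$ as a function of $\tau$. The remaining integral over $x$ is
\[
\frac\pi\eps\int(\tau^{1-b_1}\chi')'\,\bar u(\tau)\,d\tau.
\]
By Lemma~\ref{lem:ope}, we have $\bar u(\tau)=\bar u(0)+c(b_1)F_a\tau^{b_1}+o(\tau^{b_1})$. So this integral tends to $-\pi b_1c(b_1)F_a/\eps$.
\end{proof}

Let $\rho$ be the squared norm, for a smooth metric, of the canonical section of the boundary divisor of $\oM_{0,n}$. We put $q=q_{\log\rho}$. Recall that logarithmic $(1,0)$-forms on $\oM_{0,n}$ are sections of $\omega_{\log}^{\otimes2}$ along the fibers of the universal curve $\oM_{0,n+1}$, with at most simple poles at the markings. The coefficient of $dt_e/t_e$ is the coefficient of the double pole, or {\em $2$-residue}, at the node $e$.

Thus $q$ is a continuous section of $\omega_{\log}^{\otimes2}$, with $2$-residue $1$ at all nodes and $0$ at all markings. The differential $\varphi$ is a product of two logarithmic forms, so it is also such a section. Its $2$-residue is $\varphi_S$ at the node or marking that cuts out the set $S$.

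\subsection{Localization} We cover $\oM_{0,n+1}$ by finitely many charts of two kinds. Charts of the first kind avoid the sections $x=z_i$. Charts of the second kind are products of a chart of $\oM_{0,n}$ and a disc, as in Lemma~\ref{lem:taylor}; there, ``density'' refers to the result of taking the finite part in $t$. We fix a subordinate partition of unity. In both cases we have a tree with a vertex $v_0$ carrying $x$, and $\rho\asymp\prod|t_e|^2$.

Each partition in~\eqref{eq:ind} defines a stratum of $\oM_{0,n+1}$, which we call {\em critical}. Its generic curve has a central component, which carries $x$ and the singletons, and one more component for each other part. By~\eqref{eq:sums}, this curve has one or two nodes.

\begin{proposition}\label{pr:loc}
There is $c>0$ such that the logarithmic density of $Gq\bar\varphi$ is bounded as follows.
\begin{enumerate}
\item If the chart meets no critical stratum, the density is $O(\prod e^{-c\ell_e})$.
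\item Otherwise the chart meets exactly one critical stratum. The same bound holds, with the product restricted to the edges that are not nodes of the generic curve of this stratum.
\item If this curve has two nodes, cutting out $S$ and $T$, then the bound may be multiplied by
\[
L^{-1/2}e^{-c|w|},\qquad\text{where } L=\ell_S+\ell_T,\quad w=\frac{|b_S|\ell_S-|b_T|\ell_T}{\sqrt L}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The sections $q$ and $\varphi$ are bounded, so Lemmas~\ref{lem:bound} and~\ref{lem:taylor} apply. We orient the tree away from $v_0$, and we write $b_e=b_S$, where $S$ is the set of legs beyond $e$. As in~\eqref{eq:edge}, the density is bounded by $\prod|t_e|^{2\delta_e(b_e-\eps\delta_e)}$, provided that the masses
\[
s_{v_0}=k_{v_0}-3+\sum_{e\text{ leaving }v_0}\delta_e,\qquad s_v=k_v-1-\delta_{e(v)}+\sum_{e\text{ leaving }v}\delta_e
\]
are non-negative. Here $k_v$ counts the edges leaving $v$ and the legs at $v$ other than $x$, and $e(v)$ is the edge entering $v\neq v_0$. Unless stated otherwise, we take $\delta_e=\eta\operatorname{sign}(b_e)$ with $\eta>0$ small. This choice works if $k_{v_0}\geq4$.

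\smallskip

\noindent{\em Case 1: $k_{v_0}=3$.} If an edge leaving $v_0$ has $b_e>0$, we give it $\delta_e=2\eta$, and all exponents are positive. Otherwise $v_0$ defines a critical partition in three parts, and we take $\delta_e=0$ on the edges leaving $v_0$.

\smallskip

\noindent{\em Case 2: $k_{v_0}=2$.} Then $v_0$ has two edges, and $b_{e_1}+b_{e_2}=\eps$. If both values are positive, we have a critical partition in two parts, and we take $\delta_{e_j}=b_{e_j}/\eps<1$.

Otherwise we may assume that $b_{e_1}>\eps$. We take the values $\delta_e$ chosen for the tree in which $e_1$ is contracted, and we set $\delta_{e_1}=1-\delta_{e_2}$. Then $s_{v_0}=0$, and the other end of $e_1$ has the mass of the contracted vertex. The exponent of $e_1$ is positive, and the chart meets a critical stratum exactly when the contracted tree defines one.

\smallskip

Finally, suppose that there are two critical edges. We add $\eta'$ and $-\eta'$ to their values $\delta_e$, which keeps the masses non-negative. This multiplies the bound by $\exp(\pm2\eta'w\sqrt L+2\eps\eta'^2L)$. We choose $|\eta'|=\eta/\sqrt L$, with the favourable sign, and we apply the second claim of Lemma~\ref{lem:bound} to the longer of the two edges.
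\end{proof}

In particular the density is bounded. We apply~\eqref{eq:ward} to $\psi=\rho^\zeta\chi(\rho/r)$, where $\zeta>0$ and $\chi$ is a cut-off, and we let $r$ and then $\zeta$ go to $0$. This gives
\begin{equation}\label{eq:flux}
\mathcal K\,\frac{V(a)}{b_1}=\lim_{\zeta\to0}\;\zeta\;\fp\int\rho^\zeta\,Gq\bar\varphi,\qquad\text{where }\mathcal K=\frac{\pi\Lambda^{3-n}}{\prod_il(b_i)}.
\end{equation}
By Proposition~\ref{pr:loc}, only the critical strata contribute to the limit. Their contributions may be computed by dominated convergence, in the variable $\zeta\ell_S$ if there is one node, and in the variables $(\zeta L,w)$ if there are two.

\subsection{Contributions of the critical strata} Near a critical stratum we apply Lemma~\ref{lem:fact}, with the weight $\alpha(b_S)$ at the node that cuts out $S$. The conditions on the weights follow from~\eqref{eq:sums}. At each node, the conformal weights of the Liouville and matter factors add up to $1$, so no power of $|t_e|$ remains in the logarithmic density. The limit is a product of three factors.

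\smallskip

\noindent{\em The outer components.} Each part $S$ of size at least $2$ contributes $\Vol(-b_S,b|_S)$.

\smallskip

\noindent{\em The nodes.} A single node contributes $\lim\zeta\int_{|t|<1}|t|^{2\zeta-2}d^2t=\pi$. For two nodes we have $m=2w/\gamma$ in Lemma~\ref{lem:fact}, and $d\ell_Sd\ell_T=\sqrt L\,dL\,dw/(|b_S|+|b_T|)$. So two nodes contribute
\[
\frac{(2\pi)^2}{|b_S|+|b_T|}\int_0^\infty\zeta e^{-2\zeta L}dL\int_\RR\frac{e^{-2w^2/\gamma^2}}{\gamma\sqrt{2\pi}}dw=\frac{\pi^2}{|b_S|+|b_T|}.
\]

\noindent{\em The central component.} For a partition in two parts, this component has no moduli, and it contributes the product $\varphi_S$ of the $2$-residues of $q$ and $\varphi$.

For a partition in three parts, we place the corresponding special points at $0,1,\infty$. We write $p_j=b_{S_j}$, and we let $q_j$ be the $2$-residues of $q$. The contribution is
\begin{equation}\label{eq:bubble}
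\fp\int|x|^{2-2p_1}|1-x|^{2-2p_2}\,q\bar\varphi\;d^2x=-\pi\prod_{j=1}^3l(1-p_j)\cdot\sum_j\frac{q_j}{p_j}\cdot\sum_j\frac{\varphi_{S_j}}{p_j}.
\end{equation}
To prove this equality, put $u=x^{-p_1}(1-x)^{-p_2}$. Let $e_j$ be the quadratic differential with $2$-residue $1$ at the $j$-th point and $0$ at the other two. After multiplication by $x(1-x)u$, the $e_j$ become $u/x$, $u/(1-x)$ and $-u$. Computing $du$ and $d(xu)$ shows that $p_1e_1$, $p_2e_2$ and $p_3e_3$ agree modulo exact forms, which do not contribute to the finite part. So it suffices to check~\eqref{eq:bubble} when both differentials are $e_3$, and this is~\eqref{eq:cbeta}.

\smallskip

It remains to multiply the three factors. For a partition in three parts, the product of the contribution of the nodes and of $\sum q_j/p_j$ is $-\prod(-\pi/b_S)$, where $S$ runs over the parts of size at least $2$. For these parts we use $l(1-b_S)=-b_S^2\lambda(-b_S)$, and for the singletons $l(1-b_i)=1/l(b_i)$. The total is
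\[
\mathcal K\,\Big(\sum_j\frac{\varphi_{S_j}}{b_{S_j}}\Big)\prod_{|S_j|\geq2}b_{S_j}V_{S_j}.
\]
For a partition in two parts, the equality $b_S+b_T=\eps$ gives $\lambda(-b_S)\lambda(-b_T)=(\pi\eps\Lambda)^{-1}$. The total is
\[
\frac{\pi^2}\eps\,\varphi_S\,\Vol(-b_S,b|_S)\,\Vol(-b_T,b|_T)=\mathcal K\,\varphi_SV_SV_T.
\]
Inserting these values in~\eqref{eq:flux} gives~\eqref{eq:ind}. Theorems~\ref{th:ind} and~\ref{th:main} are proved.

\section{Identities for minimal strings}\label{sec:min}

We now prove Theorem~\ref{th:BZ} and Corollary~\ref{cor:JT}. Let $\eps=2/p$, and put $a_i=1-(k_i+1)\eps$. We complete this vector with $N$ coordinates equal to $1+\eps$. All the numbers $a_S$ lie in $\eps(\ZZ+\frac12)$, so $a\in\cA_{n+N}$.

We have $\alpha(1+\eps)=0$ and $\beta(1+\eps)=-\gamma$. Hence the additional points are the integration variables of $D_k$, and $\cN(k)=\Vol_{n+N}(a)/N!$. As $l(1+\eps)=-\eps\Lambda$, Theorem~\ref{th:main} reduces Theorem~\ref{th:BZ} to the identity
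\begin{equation}\label{eq:goal}
\widetilde W\coloneqq\frac{W(a)}{(-\eps)^NN!}=-p^{3-n}Z(k).
\end{equation}

\subsection{The string equation} We apply Lemma~\ref{lem:inv} to the legs $2,\ldots,n$, together with arbitrarily many legs of value $1+\eps$. The variables of the latter only appear through their sum $\tau$. If $S$ consists of $B\subset\{2,\ldots,n\}$ and of $j$ additional legs, then $a_S=1-\eps m$ with $m=1+\sum_Bk_i-2j$. So $a_S<0$ exactly when $m>r$. It follows that~\eqref{eq:curve} is polynomial in $\tau$, and we may set $\tau=-1/\eps$. With $w=x^\eps$, we obtain
\begin{equation}\label{eq:y}
y=w+w^{-1}-\eps\sum_{i\geq2}t_iw^{-k_i-1}+\sum_{m>r}c_mw^{-m},
\end{equation}
where the $c_m$ are nilpotent. We will use two facts.
\begin{itemize}
\item For $m=2r-k_1$, the coefficient of $t_2\cdots t_n$ in $c_m$ is $\eps a_1\widetilde W$.
\item Near $w=0$ we have $x=O(y^{-3/2})$, because $g_S\neq0$ implies $a_S\geq\eps/2$.
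\end{itemize}

Below, $\Res$ is the coefficient of $dw/w$, or equivalently of $dy/y$, in an expansion at $w=\infty$. Expand $x$ there in half-integral powers of $y$, and let $U(y)$ be the sum of the terms of exponent at least $-1/2$. It does not depend on the $c_m$. We set $\cQ(E)=\Res U(y)(y-E)^{-1/2}dy$.

Take $\sigma_1=0$ and $\sigma_i=t_i/p$ for $i\geq2$. We expand in the $t_i$, using
\[
(w+w^{-1}-2u)^{-1/2}=\sum_jL_j(u)w^{-j-1/2}.
\]
This gives
\begin{equation}\label{eq:leg}
\begin{gathered}
\cQ(2u)=-p\Res w^{r-1/2}(y-2u)^{1/2}dw=p\,\cP(u),\\
\Res w^{r-k_1-3/2}(y-2u)^{-1/2}dw=\partial_{\sigma_1}\cP(u).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:string}
Let $u_\pm$ be the roots of $\cP$ close to $\pm1$. At $w=\infty$ we have
\[
x-U(y)=\frac p2\sum_\pm\int_0^{u_\pm}\cP(u)\,(y-2u)^{-3/2}du.
\]
\end{lemma}

\begin{proof}
Every Laurent polynomial in $w$ is a multiple of $1-w^{-2}$ plus a combination of $1$ and $w+w^{-1}$. So, order by order in the $t_i$, we find a change of variable $w=z^2(1+\cdots)$, given by a Laurent polynomial in $z^2$, such that $y=A+B(z^2+z^{-2})$ with $A$ and $B-1$ nilpotent.

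Then $x=w^{p/2}$ is an odd Laurent polynomial in $z$, and it is $O(z^3)$ at $0$. Hence $x(z)\pm x(1/z)$ equals $U(y)+O(y^{-3/2})$ at infinity. It is also the product of $(y-A\pm2B)^{1/2}$ and a polynomial in $y$.

Let $U_E$ be $(y-E)^{1/2}$ times the polynomial part of $U(y)(y-E)^{-1/2}$. We have
\[
U_E=U-\cQ(E)(y-E)^{-1/2}+O(y^{-3/2}),
\]
with no error term for $E=0$. Therefore $E_\pm=A\pm2B$ are roots of $\cQ$, so that $E_\pm=2u_\pm$, and $2x=U_{E_+}+U_{E_-}$. The function $(y-E)^{1/2}\partial_EU_E$ is a polynomial in $y$, and by the last display it equals $-\cQ'(E)$. Integrating by parts, we find
\[
U_{E_\pm}=U+\frac12\int_0^{E_\pm}\cQ(E)(y-E)^{-3/2}dE.\qedhere
\]
\end{proof}

Let $m=2r-k_1$. We expand $w^m=x^{\eps m}$ to first order in $x-U$. The remainder is $O(y^{m-p-3})$, so
\[
c_m=-\frac1m\Res w^mdy=-\frac1m\Res U^{\eps m}dy-\eps\Res w^{m-p/2}(x-U)\,dy.
\]
By~\eqref{eq:y}, each variable $t_i$ lowers the degree in $y$ by at least $k_i+2$. So the coefficient of $t_2\cdots t_n$ in $U^{\eps m}$ has degree at most $2r-|k|-2(n-1)\leq-3$, and it has no residue.

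In the last term we use Lemma~\ref{lem:string}, integrate by parts in $y$, and apply~\eqref{eq:leg}. Since $m-p/2=pa_1/2$, this term equals
\[
-p\,a_1\sum_\pm\int_0^{u_\pm}\cP\,\partial_{\sigma_1}\cP\,du=-p\,a_1\sum_\pm\partial_{\sigma_1}\Big(\frac12\int_0^{u_\pm}\cP^2du\Big).
\]
The polynomial $\cP^2$ is invariant under $u\mapsto-u$, $\sigma_i\mapsto(-1)^{k_i}\sigma_i$. As $|k|$ is odd, the two roots contribute equally to the coefficient of $t_2\cdots t_n$. We conclude that $\eps a_1\widetilde W=-2p^{2-n}a_1Z(k)$. This is~\eqref{eq:goal}, and Theorem~\ref{th:BZ} is proved.

For example, let $p=5$ and $k=(1,1,1,1,1)$. Then $N=1$ and $W(a)=-48/125$, while the string equation gives $Z(k)=-24$.

\subsection{The limit of large $p$} Under the assumptions of Corollary~\ref{cor:JT}, and for large $p$, we have $|k|\geq p-2$, and the terms of $\cP$ with $|B|\geq2$ vanish. Lagrange inversion then gives
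\[
Z(k)=(-1)^n\Big(\frac1{L_r}\frac d{du}\Big)^{n-3}\bigg(\frac{\prod_iL_{r-k_i-1}}{L_r}\bigg)\bigg|_{u=1}.
\]
Put $I(v)=\sum_d(v/2)^d/d!^2$. If $j/r\to\theta$, then $L_j(1+v/r^2)$ tends to $I(\theta^2v)$ coefficientwise. Therefore
\[
(-1)^nr^{6-2n}Z(k)\longrightarrow\Big(\frac1{I(v)}\frac d{dv}\Big)^{n-3}\bigg(\frac{\prod_iI(\theta_i^2v)}{I(v)}\bigg)\bigg|_{v=0}=\int_{\oM_{0,n}}\exp\Big(-\frac{\kappa_1}2+\sum_i\frac{\theta_i^2}2\psi_i\Big).
\]
The last equality combines the multinomial formula for $\psi$-integrals in genus $0$ with the rule of~\cite{KMZ}, which replaces $e^{c\kappa_1}$ by additional markings carrying the class $\psi(1-e^{-c\psi})$. The right-hand side is $(-1)^{n-3}V^{WP}_{0,n}(\theta)$. Since $r\sim p/2$, formula~\eqref{eq:goal} gives $(4/p)^{n-3}\widetilde W\to V_{0,n}^{WP}(\theta)$, which is Corollary~\ref{cor:JT}.

\end{document}
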